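# The Hu–Yau conjecture in every codimension, and the exact locus where a symplectic flop is a Mukai flop

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bimeromorphic map of compact Kähler holomorphic symplectic manifolds whose indeterminacy locus has codimension $k$ is a composition of maps that are Mukai elementary transformations outside codimension $k+1$. Amerik, Soldatenkov and Verbitsky proved the case $k=2$ for irreducible manifolds with $b_2\ge 6$. We also determine exactly where a flop fails to be a Mukai flop: at the points where the dimension of its exceptional fibres jumps.

## 1. Introduction

A *symplectic manifold* will mean a connected compact Kähler manifold $M$ of dimension $2n$ with a holomorphic symplectic form $\sigma$. It need not be projective, simply connected or irreducible. A bimeromorphic map $\varphi$ between such manifolds is an isomorphism in codimension one. We use it to identify second cohomology groups and to transport $\sigma$. Since it preserves $\sigma^n$, it is an open embedding outside its indeterminacy locus $I(\varphi)$.

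For $c\ge2$, let $O_c$ be the cone of square-zero matrices of size $c+1$ and rank at most one. The Mukai flop is the diagram $T^*\mathbb P^c\to O_c\leftarrow T^*\check{\mathbb P}^c$.

Let $X\to Y\leftarrow X'$ be small resolutions of a normal space. A point $y\in Y$ is a *Mukai point of type $c$* if the germ of the diagram over $y$ is the product of a smooth germ with the germ of the Mukai flop over the vertex. The map $X\dashrightarrow X'$ is a *Mukai elementary transformation in codimension $k$* if $\operatorname{Sing}Y$ is non-empty and consists of Mukai points of type $k$. A *Hu–Yau transformation of codimension $k$* is a map that becomes such a transformation after closed analytic subsets of codimension $>k$ are removed from source and target. For $k=2$ this is [ASV, Definition 2.3].

A *flop* is a diagram $M\xrightarrow{\pi}N\xleftarrow{\pi^+}M^+$ of small resolutions of a singular normal compact space by symplectic manifolds, such that $\kappa+\kappa^+\in\pi^*H^2(N,\mathbb R)$ for some Kähler classes $\kappa$ on $M$ and $\kappa^+$ on $M^+$.

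### Previous results

- Birational maps of projective symplectic fourfolds are compositions of Mukai flops, by Wierzba–Wiśniewski [WW] and Burns–Hu–Luo [BHL].
- Amerik, Soldatenkov and Verbitsky [ASV, Theorem 2.5] proved a conjecture of Hu and Yau [HY] in the following form. If $M$ is irreducible, $b_2(M)\ge6$ and $\operatorname{codim}I(\varphi)=2$, then $\varphi$ is a composition of Hu–Yau transformations of codimension two.
- General fibres of symplectic contractions were studied in [CMSB, §8]. Recently D. Li and Y. Li [LL] showed that the $O_c$ are the only isolated algebraic symplectic singularities of dimension $\ge 4$ with a projective symplectic resolution.
- The whole exceptional locus of a small contraction of a projective symplectic manifold is a projective bundle if it is assumed to be a smooth fibration over its image [HY, Theorem B].

### New results

**Theorem A.** *Let $\varphi:M\dashrightarrow M'$ be a bimeromorphic map of symplectic manifolds of dimension $2n$ that is not an isomorphism. Put $k=\operatorname{codim}I(\varphi)$. Then $2\le k\le n$, and:*

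1. *$\varphi$ is a finite composition of flops. Each is an isomorphism on the image of $M\setminus I(\varphi)$ and has exceptional locus of codimension $\ge k$.*
2. *$\varphi$ is a finite composition of Hu–Yau transformations of codimension $k$ between symplectic manifolds.*
3. *If $k=n$, then $\varphi$ is a composition of Mukai elementary transformations, with nothing removed.*

The results above do not describe the special fibres of a flop, which [ASV] discards. The next theorem says exactly which fibres must be discarded. It is new already for flops of codimension two.

**Theorem B.** *Let $M\xrightarrow{\pi}N\leftarrow M^+$ be a flop, and let $\Sigma=\operatorname{Sing}N$, with its reduced structure. For $y\in\Sigma$ the following are equivalent:*

- *(a) $y$ is a Mukai point;*
- *(b) $\Sigma$ is smooth at $y$;*
- *(c) $\dim\pi^{-1}(y')$ is constant for $y'\in\Sigma$ near $y$.*

*Moreover, for every irreducible component $B$ of $\operatorname{Sing}\Sigma$, the fibre over a general point of $B$ has dimension exactly $\frac12\operatorname{codim}_NB$.*

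In particular, **a flop whose non-trivial fibres all have the same dimension is a Mukai elementary transformation everywhere.** No smoothness, normality or irreducibility of the exceptional locus is assumed.

The set $\operatorname{Sing}\Sigma$ can be non-empty, as in Markman's stratified flops [Ma]. We do not classify the fibres over it.

The proof of Theorem A follows two ideas of [ASV]: moving along a segment of Kähler classes, and tracking the symplectic rank. It combines them with [LL] and with the contraction theorem of Hacon–Xie [HX]. Theorem B needs a new argument, given in §5. We flop the twistor family, view the twistor parameter as a pairing between the two families of projective spaces, and use its determinant to show that neither family degenerates.

## 2. Results used

**(T1)** [LL, Theorem 1.1]. Let $(Y,0)$ be an isolated algebraic symplectic singularity of dimension $2c\ge4$, and $X\to Y$ a projective symplectic resolution. Then the analytic germ of $X\to Y$ over $0$ is that of $T^*\mathbb P^c\to O_c$ over the vertex.

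**(T2)** [HX, Theorem 1.4]. A nef and big $(1,1)$-class on a compact Kähler manifold with trivial canonical bundle is the pull-back of a Kähler class under a bimeromorphic morphism onto a normal compact Kähler space. We use this only for Theorem A.

**(T3)** [Ka, Theorem 2.3]; for the analytic setting see [BL, §3] and [ASV, Proposition 4.9]. Let $\pi:M\to N$ be a small contraction of a symplectic manifold, and $\Sigma=\operatorname{Sing}N$. The *strata* are the connected components of $N_{\rm reg}$, $\Sigma_{\rm reg}$, $(\operatorname{Sing}\Sigma)_{\rm reg}$, and so on. Each stratum $R$ has a symplectic form $\sigma_R$. Near $y\in R$, the map $\pi$ is the symplectic product of $(R,\sigma_R)$ with a small symplectic resolution $(X,\sigma_X)\to Y\ni 0$, called the *slice* at $y$.

**(T4)** We use the following standard facts for analytic spaces, locally on the base.

- *Vanishing* [Na]. If $Z$ is klt, $f$ is projective, and $D$ is a $\mathbb Q$-Cartier integral divisor with $D-K_Z$ $f$-ample, then $R^if_*\mathcal O_Z(D)=0$ for $i>0$.
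- *Finite generation* [Fu]. If $f$ is a projective bimeromorphic morphism from a manifold with trivial canonical bundle and $L$ is a line bundle, then $\bigoplus_{j\ge0} f_*L^{j}$ is finitely generated.
- *Inversion of adjunction* [K13, Theorem 4.9], [KM98, §5.4]. Let $G$ be a prime divisor on a normal space $Z$ with $K_Z+G$ $\mathbb Q$-Cartier. Then $(Z,G)$ is plt near $G$ if and only if the normalization of $G$, with its different, is klt. In that case $G$ is normal. The proofs use only resolution and relative vanishing, so they apply to analytic spaces.
- *Negativity* [KM98, Lemma 3.39], [HX, §2]. If $f$ is proper and bimeromorphic, $D$ is an exceptional $\mathbb R$-Cartier divisor and $-D$ is $f$-nef, then $D\ge0$ and its support is a union of fibres.

## 3. Local structure of a flop

Fix a flop. A small morphism is an isomorphism over smooth points, so the exceptional locus of $\pi$ is $\pi^{-1}(\Sigma)$.

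**Lemma 3.1.** *Over a small neighbourhood of any $y\in N$ there is a $\pi$-ample line bundle $L$ whose inverse extends to a $\pi^+$-ample line bundle $L^+$. Moreover $\sigma=d\theta$ there, for a holomorphic $1$-form $\theta$.*

*Proof.* Work over a small contractible Stein neighbourhood. By Grauert–Riemenschneider, $H^i(\mathcal O)=0$ for $i>0$ on both resolutions. Hence $\operatorname{Pic}=H^2(\mathbb Z)$, and exact real $(1,1)$-forms are $i\partial\bar\partial$-exact.

The two groups $H^2$ are identified, and $\kappa=-\kappa^+$ in them. Write $\kappa=\sum a_jc_1(L_j)$ with $a_j\in\mathbb R$. Up to $i\partial\bar\partial$-exact terms, the two Kähler forms are combinations of curvature forms of the $L_j$, with coefficients $a_j$ and $-a_j$. Both remain positive near the compact fibres when the $a_j$ are replaced by nearby rationals. Clearing denominators gives $L$.

Thus $\pi$ is a locally projective crepant contraction. Closed holomorphic $2$-forms are exact near its fibres by [WW, §2.4]. ∎

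Locally $M^+=\operatorname{Proj}\bigoplus_j\pi_*L^{-j}$. Since $\operatorname{Pic}=H^2(\mathbb Z)$, the bundle $L$ is pulled back from the slice. So the whole flop is locally the product of $R$ with a slice diagram $X\to Y\leftarrow X^+$.

An exact holomorphic form on a projective manifold vanishes. Resolving subvarieties of a fibre, we see that they are all isotropic. By (T3),
$$\dim\pi^{-1}(y)\le\tfrac12\operatorname{codim}R\qquad(y\in R),\tag{3.1}$$
and for every holomorphic map $u$ from a manifold to $\pi^{-1}(R)$,
$$u^*\sigma=(\pi u)^*\sigma_R.\tag{3.2}$$

**Lemma 3.2.** *Let $p:W\to M$ and $q:W\to M'$ resolve a bimeromorphic map of symplectic manifolds. If $A\subset M$ and $A'\subset M'$ are non-empty proper closed analytic subsets with $p^{-1}A=q^{-1}A'$, then $\operatorname{codim}A=\operatorname{codim}A'$.*

*Proof.* On a manifold, $\operatorname{codim}A$ is the least log discrepancy of a divisor with centre in $A$. The same divisors have centre in $A'$. Their discrepancies agree because $K_{W/M}=K_{W/M'}$. ∎

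In particular, $\pi^{-1}(y)$ and $(\pi^+)^{-1}(y)$ have the same dimension.

**Proposition 3.3.** *Every smooth point of $\Sigma$ is a Mukai point.*

*Proof.* The slice $Y$ has an isolated singularity. Its dimension $2c$ is at least four, because $\pi:X\to Y$ is small. To apply (T1) we must algebraize.

Take $L$ very ample. The germ $(Y,0)$ is algebraic [Ar, Theorem 3.8]. The sheaf $\pi_*L$ is locally free away from $0$, so its completion comes from an algebraic sheaf on an étale neighbourhood [El, Théorème 3]. Finite modules over a Noetherian local ring with isomorphic completions are isomorphic, so $\pi_*L$ is algebraic. Now $X$ is the closure of $Y\setminus0$ in $\mathbb P(\pi_*L)$. Hence $\pi$ is an algebraic projective morphism.

Write $\sigma_X=d\theta$. By relative GAGA there is an algebraic $1$-form $\theta'$ with $\theta-\theta'\in\mathfrak m_0^2\,\pi_*\Omega^1_X$. Then $d\theta'=\sigma_X$ at every point of $\pi^{-1}(0)$. So $d\theta'$ is an algebraic symplectic form near that fibre.

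By (T1), $X\to Y$ is the germ of $T^*\mathbb P^c\to O_c$. Then $L=\mathcal O(d)$ with $d>0$, and $X^+=\operatorname{Proj}\bigoplus_j\pi_*L^{-j}$ is the Mukai flop. ∎

Together with (3.1), this gives
$$\operatorname{codim}\pi^{-1}(\Sigma)=\tfrac12\operatorname{codim}\Sigma.\tag{3.3}$$
We call this number the *codimension of the flop*. It lies between $2$ and $n$.

## 4. The flop of the twistor family

The Ricci-flat Kähler form $\omega\in\kappa$ is hyperkähler. Theorem B does not depend on the choice of $\sigma$, so in §§4–5 we take $\sigma=\omega_J+i\omega_K$.

Let $X\to Y\leftarrow X^+$ be the slice at a point $y\in\Sigma$, of dimension $2m$. Put $S=\operatorname{Sing}Y$. Let $E,E^+$ be the exceptional loci and $F,F^+$ the fibres over $0$. By Proposition 3.3, $E$ and $E^+$ are $\mathbb P^c$-bundles over any part of $S_{\rm reg}$ of dimension $2m-2c$. We shrink neighbourhoods of $0$ freely.

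**Lemma 4.1.** *There are projective bimeromorphic morphisms $\mathcal X\to\mathcal Y\leftarrow\mathcal X^+$ onto a normal Stein space, and a function $t$ on $\mathcal Y$, with the following properties.*

1. *$\mathcal X$ and $\mathcal X^+$ are smooth of dimension $2m+1$, with trivial canonical bundles. The equation $t=0$ cuts out the slice diagram.*
2. *Both morphisms are isomorphisms over $\mathcal Y\setminus S$. There is a relatively ample line bundle $\mathcal L$ on $\mathcal X$ whose inverse extends to a relatively ample $\mathcal L^+$ on $\mathcal X^+$.*
3. *Near $S_{\rm reg}$, the blow-ups $\operatorname{Bl}_E\mathcal X$ and $\operatorname{Bl}_{E^+}\mathcal X^+$ coincide, with exceptional divisor $E\times_SE^+$. On each fibre $\mathbb P^c\times\mathbb P^c$, the normal bundle of this divisor is $\mathcal O(-1,-1)$, and the strict transform of $X$ cuts out the zero divisor of a nondegenerate bilinear form.*

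*Proof.* **Construction of $\mathcal X$.** Let $\mathcal M\to\Delta$ be the twistor family, with symplectic forms $\sigma_t=\sigma+2t\omega-t^2\bar\sigma$. Under $\sigma:T_M\cong\Omega^1_M$, its Kodaira–Spencer class is a non-zero multiple of $\kappa$. Since $R^1\pi_*\mathcal O_M=0$, the map $\pi$ extends to a morphism $\mathcal M\to\mathcal N$, where $\mathcal N$ is a flat deformation of $N$ [KM92, Proposition 11.4].

Lift to $\mathcal N$ the coordinates on the factor $R$ at $y$. Let $\mathcal Y$ be their zero locus and $\mathcal X$ its preimage. The Cartier divisors $t=0$ in these spaces are $Y$ and $X$. So $\mathcal Y$ is normal and $\mathcal X$ is smooth. The map $\Pi:\mathcal X\to\mathcal Y$ is an isomorphism near $Y\setminus S$, and $K_{\mathcal X}$ is trivial by adjunction. The germs of $X$ and $\mathcal X$ along $F$ both have Picard group $H^2(F,\mathbb Z)$. Thus $L$ extends to a relatively ample $\mathcal L$.

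As a smooth manifold $\mathcal M=M\times\Delta$, and we may assume that $\mathcal X$ projects into an open set where $\sigma$ is exact. Suppose that $C\subset\mathcal X_t$ is a compact curve with $t\ne0$. Then $\sigma$, $\bar\sigma$ and $\sigma_t$ integrate to zero on $C$, and so does $\omega$. The Kähler form of $\mathcal M_t$ is a combination of $\omega,\sigma,\bar\sigma$, so $C$ has zero area, which is impossible. Hence $\Pi$ is an isomorphism over $\mathcal Y\setminus S$.

**Construction of $\mathcal X^+$.** By (T4), $\mathcal X^+=\operatorname{Proj}\bigoplus_j\Pi_*\mathcal L^{-j}$ is a normal small modification of $\mathcal Y$. Let $X'$ be its divisor $t=0$. The pair $(\mathcal X^+,X')$ has the same discrepancies as $(\mathcal X,X)$. It is therefore plt, and $X'$ is normal.

By adjunction $X'\to Y$ is crepant. The space $Y$ is terminal, since it has a small crepant resolution, so $X'\to Y$ is small. A negative power of $L$ extends to an ample bundle on $X'$. Hence $X'=X^+$, and $\mathcal X^+$ is smooth because this Cartier divisor is smooth. This proves (1) and (2).

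**Proof of (3).** Let $P\cong\mathbb P^c$ be a fibre over $S_{\rm reg}$. By (3.2), $\sigma$ identifies $N_{E/X}|_P$ with $\Omega^1_P$. The submanifold $\mathcal X\subset\mathcal M$ is transversal to $E\times R$. Therefore the class of the extension
$$0\to\Omega^1_P\to N_{E/\mathcal X}|_P\to\mathcal O_P\to0$$
is the image of the Kodaira–Spencer class, a non-zero multiple of $\kappa|_P$. So this is the Euler sequence, and $N_{E/\mathcal X}|_P=\mathcal O(-1)^{c+1}$.

The exceptional divisor of $\operatorname{Bl}_E\mathcal X$ thus has fibres $P\times\check P$ and normal bundle $\mathcal O(-1,-1)$ on them. The strict transform of $X$ cuts out the incidence divisor. Blowing down the other ruling, by the Fujiki–Nakano criterion, gives a small modification on which $\mathcal L^{-1}$ is relatively ample. This modification is $\mathcal X^+$. ∎

## 5. Proof of Theorem B

Let $B$ be a component of $\operatorname{Sing}\Sigma$, and let $y\in B$ be a smooth point of $\operatorname{Sing}\Sigma$. Use the notation of §4 at $y$. Then $2m=\operatorname{codim}B$ and $\operatorname{Sing}S=\{0\}$. Put $S^\circ=S\setminus0$. Every branch of $S$ has even dimension at least two.

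By (3.1), $\dim F\le m$. We assume
$$\dim F=\dim F^+\le m-1$$
and prove that $S$ is smooth at $0$, which is a contradiction.

### Step 1. The germ $S$ is irreducible

Let $Z$ be the normalized graph of $\mathcal X\dashrightarrow\mathcal X^+$, with projections $p$ and $q$. Its fibre $Z_0$ over $0\in\mathcal Y$ is connected, positive-dimensional, and finite over $F\times F^+$. Thus
$$\dim Z_0\le 2m-2=\dim Z-3.\tag{5.1}$$
Away from $Z_0$, the space $Z$ is the blow-up of Lemma 4.1(3). So it has exactly one exceptional prime divisor $G_i$ for each branch $S_i$ of $S$. Distinct $G_i$ can meet only inside $Z_0$.

The bundle $p^*\mathcal L\otimes q^*\mathcal L^+$ is ample over $\mathcal Y$ and trivial over $\mathcal Y\setminus S$. Hence it equals $\mathcal O_Z(-\sum d_iG_i)$ for some integers $d_i$. Restricting to $\mathbb P^c\times\mathbb P^c$ shows that $d_i>0$ is the degree of both $\mathcal L$ and $\mathcal L^+$ on lines in the fibres over $S_i\setminus0$. The effective Cartier divisor $\sum d_iG_i$ is negative on every curve in $Z_0$, so it contains $Z_0$.

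We apply Grothendieck's connectedness theorem [SGA2, XIII 2.1]: the germ of a Cartier divisor in a normal space $Z$ cannot be disconnected by removing an analytic subset of dimension $\le\dim Z-3$. By (5.1), the $G_i$ are pairwise disjoint. Each meets the connected set $Z_0$, and together they cover it. So there is only one of them.

Write $G$ for this divisor and $\dim S=2m-2c$. Then
$$p^*\mathcal L\otimes q^*\mathcal L^+=\mathcal O_Z(-dG),\qquad K_Z\sim cG,\qquad \operatorname{div}(t)=G+\widetilde X,\tag{5.2}$$
where $\widetilde X$ is the strict transform of $X$. Also $E=p(G)$. Replacing $\mathcal L$ by a power, we assume that $\mathcal L$ and $\mathcal L^+$ are relatively very ample.

### Step 2. Every rational curve in $\mathcal X$ or $\mathcal X^+$ has degree at least $d$

Compact curves lie in fibres over $\mathcal Y$, and the claim is clear over $S^\circ$. Suppose that $f:\mathbb P^1\to F$ is the normalization of a rational curve of least degree, and that this degree is less than $d$. Then all small deformations of $f$ in $\mathcal X$ stay in $F$. Hence
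$$\dim_f\operatorname{Hom}(\mathbb P^1,F)\ge\chi(f^*T_{\mathcal X})=2m+1.$$
Fix two points of $\mathbb P^1$ with distinct images. The deformations preserving these images have dimension at least $2m+1-2\dim F\ge3$. Bend-and-break [K96, II.5] gives a rational curve of smaller degree in $F$, a contradiction. The same argument applies to $\mathcal X^+$.

### Step 3. The bundle over $S^\circ$ extends over a modification of $S$

This step is a variant of a result of Höring–Novelli [HN]; we give a direct proof.

Embed $\mathcal X\subset\mathbb P^a\times\mathcal Y$ by $\mathcal L$. Let $H$ be the space of morphisms $\mathbb P^c\to\mathbb P^a$ given by forms of degree $d$ without common zero. It is open in a projective space, and it is covered by the invariant affine sets on which the resultant of $c+1$ linear combinations of the forms is non-zero. These morphisms are finite, so their stabilizers in $\mathrm{PGL}_{c+1}$ are finite. Thus $H$ consists of GIT-stable points. The geometric quotient $\overline H=H/\mathrm{PGL}_{c+1}$ is quasi-projective, and a power of $\mathcal O_H(1)$ descends to an ample bundle on it.

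Consider the closed analytic set
$$\{([f],s)\in\overline H\times S:\ f(\mathbb P^c)\times\{s\}\subset\mathcal X\}.$$
For $s\in S^\circ$, any such $f$ is an isomorphism onto the fibre, by comparison of degrees. So over $S^\circ$ this set is the graph of a holomorphic map $S^\circ\to\overline H$. Let $S'$ be the irreducible component containing the graph.

*The map $S'\to S$ is proper.* Let $K\subset S$ be a compact neighbourhood of $0$. For $s\in K\setminus 0$, choose a tuple of forms $f$ parametrizing the fibre, and put $h(x)=\|f(x)\|^{1/d}$ for $x\in\mathbb C^{c+1}$. We claim that
$$h(x+x')\le C\,\bigl(h(x)+h(x')\bigr)\tag{5.3}$$
with $C$ independent of $s$ and $f$.

Otherwise there is a sequence of lines in these fibres for which the best constant on the corresponding plane $\mathbb C^2$ tends to infinity. A subsequence converges to a genus-zero stable map of degree $d$ into a fibre. By Step 2 its domain is irreducible. So, after linear changes of coordinates on $\mathbb C^2$ and rescaling, the restricted tuples converge to a tuple without common zero. The restricted functions $h$ are then uniformly comparable to the Euclidean norm. These changes do not affect the best constant, so we have a contradiction. This proves (5.3).

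Now choose a basis $e_0,\dots,e_c$ that maximizes $|\det(e_0,\dots,e_c)|$ subject to $h(e_i)\le1$. In this basis,
$$\max|x_i|\le h(x)\le C'\max|x_i|,$$
with $C'$ depending only on $C$ and $c$. The first inequality follows by replacing $e_i$ with $x/h(x)$, and the second follows from (5.3). The tuples satisfying these inequalities form a compact set and have no common zeros. Hence $K\setminus0$ has relatively compact image in $\overline H$, which proves properness.

*Points of $S'$ have trivial stabilizers.* A non-trivial element of finite order in $\mathrm{PGL}_{c+1}$ preserves some line and acts non-trivially on it. If it stabilized $f$, the image of that line would have degree at most $d/2$, contrary to Step 2.

Over the free locus, $H\to\overline H$ is a principal bundle. We obtain a $\mathbb P^c$-bundle $\rho:P\to S'$ and a morphism $g:P\to\mathcal X$ that is finite on the fibres of $\rho$. Put $\mathcal A=\rho_*g^*\mathcal L$. This vector bundle is the descent of $\mathcal O_H(1)\otimes\operatorname{Sym}^d(\mathbb C^{c+1})^*$. Therefore **$\det\mathcal A$ is ample over $S$.**

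Construct $S'^+$, $P^+$ and $\mathcal A^+$ in the same way from $\mathcal X^+$.

### Step 4. The modifications are finite

Let $T$ be the normalization of the closure of $S^\circ$ in $S'\times_SS'^+$. Pull all the bundles back to $T$. The normal space $P\times_TP^+$ maps to $\mathcal X\times\mathcal X^+$ and agrees with $G$ over $S^\circ$. Since $G$ is finite over $\mathcal X\times\mathcal X^+$, we get a proper bimeromorphic morphism
$$\nu:P\times_TP^+\to G.$$

By (5.2), $t^d$ is a holomorphic section of $p^*\mathcal L\otimes q^*\mathcal L^+$ with zero divisor $d\widetilde X$. Its pull-back by $\nu$ is a section
$$\tau\in H^0(T,\mathcal A\otimes\mathcal A^+).$$
At a point of $S^\circ$, Lemma 4.1(3) shows that in suitable coordinates
$$\tau=\Bigl(\sum_i x_iy_i\Bigr)^d=\sum_{|I|=d}\binom dI x^Iy^I .$$
This tensor is nondegenerate. So $\det\tau$ is a holomorphic section of the relatively ample bundle $\Lambda=\det\mathcal A\otimes\det\mathcal A^+$, with no zeros over $S^\circ$.

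Let $u$ be a section of $\Lambda^j$. The function $u/(\det\tau)^j$ is holomorphic on $S^\circ$. Since $\dim S\ge2$, it extends to the normalization of $S$, and hence to $T$. For large $j$ the sections $u$ have no common zero, so $\det\tau$ vanishes nowhere.

Thus $\Lambda$ is both trivial and ample over $S$, and $T\to S$ is finite. It follows that $T$ is the normalization of $S$, that $g:P\to\mathcal X$ is finite, and that $\nu$ is the normalization of $G$. By Step 1, $T$ has one point over $0$. After shrinking, $P\cong P^+\cong\mathbb P^c\times T$.

### Step 5. We have $S=T$ and $E=\mathbb P^c\times S$

Pull back $\sigma_X$ along $g:\{x\}\times T\to X$, for any $x\in\mathbb P^c$. The resulting form is symplectic on $S^\circ$ by (3.2), and it is holomorphic on every resolution of $T$. Its top power shows that $K_T$ is trivial and that $T$ has canonical singularities.

So the normalization $\mathbb P^c\times\mathbb P^c\times T$ of $G$ is klt. Its different is zero, because $Z$ and $G$ are smooth outside $Z_0$, and $\nu^{-1}(Z_0)$ has codimension $\dim T\ge2$. By (5.2), $G$ and $K_Z$ are $\mathbb Q$-Cartier. Inversion of adjunction shows that $(Z,G)$ is plt. Hence $G$ is normal and $Z$ is klt.

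The divisor $-G-K_Z\sim-(c+1)G$ is ample over $\mathcal Y$, and therefore over $\mathcal X$. By vanishing, $\mathcal O_Z(-G)$ has no higher direct images on either space. Pushing forward
$$0\to\mathcal O_Z(-G)\to\mathcal O_Z\to\mathcal O_G\to0$$
gives surjections $\mathcal O_{\mathcal Y}\to\mathcal O_T$ and $\mathcal O_{\mathcal X}\to g_*\mathcal O_P$. So the finite maps $T\to\mathcal Y$ and $g$ are closed embeddings.

### Step 6. The germ $S$ is smooth

The relative tangent bundle of $E=\mathbb P^c\times S\to S$ is a subbundle of $T_X|_E$. Its $\sigma_X$-orthogonal $\mathcal K$ is a subbundle of rank $2m-c=\dim E$. By (3.2), $\mathcal K=T_E$ over $S^\circ$. Since $E$ is reduced, every local section of $\mathcal K$ is a vector field on $E$.

The flows of these vector fields preserve $\operatorname{Sing}E$. At a smooth point of $\operatorname{Sing}E$, the fibre of $\mathcal K$ would therefore lie in the tangent space of $\operatorname{Sing}E$. This is impossible for dimension reasons. So $E$ is smooth, and hence so is $S$.

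This contradiction proves $\dim F=m$, which is the last assertion of Theorem B.

### The equivalences

Proposition 3.3 gives (b)⇒(a), and (a)⇒(c) is clear.

Suppose that (b) fails at $y$. Choose a component $B\ni y$ of $\operatorname{Sing}\Sigma$ and a component $\Sigma'\supsetneq B$ of $\Sigma$. Every neighbourhood of $y$ contains general points of both. The fibres over them have the different dimensions $\frac12\operatorname{codim}B$ and $\frac12\operatorname{codim}\Sigma'$. So (c) fails. ∎

## 6. Proof of Theorem A

Choose Kähler classes $\alpha_0$ on $M$ and $\alpha_1$ on $M'$, and put $\alpha_s=(1-s)\alpha_0+s\alpha_1$. We use Fujiki's criterion: a bimeromorphic map of symplectic manifolds that takes a Kähler class to a Kähler class is an isomorphism.

**Lemma 6.1.** *There are numbers $0=s_0<\dots<s_{r+1}=1$ and bimeromorphic symplectic models $M=M_0,\dots,M_r=M'$ such that $\alpha_s$ is Kähler on $M_i$ for $s_i<s<s_{i+1}$.*

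*Proof.* For small $\varepsilon>0$ the class $\alpha_1-\varepsilon\alpha_0$ is Kähler on $M'$. So on $M$ the class $\alpha_1$ contains a Kähler current that is smooth outside codimension two.

**Irreducible case.** Let $X$ be an irreducible symplectic manifold. Consider a segment from a Kähler class to a class containing such a current. By [Bo, §4] and [Hu], it lies in the interior of the closure of the union of the Kähler cones of the models of $X$. These cones are among the chambers cut out in the positive cone by the hyperplanes orthogonal to the MBM classes, which are certain integral $(1,1)$-classes [AV]. No such hyperplane contains the segment.

We get the required subdivision of the segment if the hyperplanes are locally finite. This holds for $b_2\ge5$ by results of Amerik–Verbitsky, recalled in [ASV, Theorem 3.4]. It is trivial when the Picard number is at most one.

In the remaining case the Picard number and $h^{1,1}$ both equal $2$, so $X$ is projective. The segment consists of big classes. By [BCHM, Corollary 1.1.5], only finitely many ample cones of models meet a small neighbourhood of it. Their closures cover the segment, and their boundaries form finitely many rays. This again gives the subdivision.

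**General case.** Take a finite étale Galois cover $\widehat M=A\times\prod X_j\to M$ with group $\Gamma$, where $A$ is a torus and the $X_j$ are irreducible symplectic [Be]. The pull-back of $\alpha_s$ is a sum of classes on the factors.

Restrict the current above to general slices. This shows that the component on $A$ is big, hence Kähler, and that the irreducible case applies to each $X_j$. We obtain a subdivision and models $\widehat M_i=A\times\prod X_{j,i}$. The group $\Gamma$ fixes a Kähler class on $\widehat M_i$, so it acts biholomorphically there.

This action is free. Indeed, an element $\gamma\ne1$ acts on $\widehat M$ as a product $(\gamma_A,\gamma_X)$, where $\gamma_X$ permutes the factors $X_j$ [Be]. Since $\gamma$ preserves $\sigma=\sigma_A+\sum\sigma_j$, it permutes the $\sigma_j$. It therefore permutes the monomial basis of $H^*(\prod X_j,\mathcal O)$, which lies in even degrees and contains $1$. The holomorphic Lefschetz number of $\gamma_X$ is thus positive, and $\gamma_X$ has a fixed point. So $\gamma_A$ has none, and $\gamma$ has no fixed point on $\widehat M_i$.

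Put $M_i=\widehat M_i/\Gamma$. Fujiki's criterion gives $M_0=M$ and $M_r=M'$. ∎

### Proof of (1) and (3)

Let $p_i:W\to M_i$ be a common Kähler resolution. All the $p_i$ have the same exceptional divisors.

Fix $1\le i\le r$. The class $\alpha_{s_i}$ is nef and big on $M_{i-1}$ and on $M_i$, so (T2) gives a contraction of each. The difference $p_{i-1}^*\alpha_{s_i}-p_i^*\alpha_{s_i}$ is the class of an exceptional divisor. It vanishes by negativity, applied over both manifolds. Hence the two maps from $W$ to the contracted spaces have the same fibres. By normality we obtain a diagram $M_{i-1}\to N_i\leftarrow M_i$.

For small $\varepsilon>0$, the classes $\kappa=\alpha_{s_i-\varepsilon}$ and $\kappa^+=\alpha_{s_i+\varepsilon}$ are Kähler on $M_{i-1}$ and $M_i$ respectively. Their sum is pulled back from $N_i$.

Let $D_i$ be the exceptional $\mathbb R$-divisor with class $p_{i-1}^*\alpha_1-p_i^*\alpha_1$. Numerically over $N_i$, the divisor $-D_i$ is a positive multiple of $p_{i-1}^*\kappa+p_i^*\kappa^+$. By negativity, $D_i\ge0$, and its support contains the whole fibre over every point where one of the two contractions is not an isomorphism. Since $D_i$ is exceptional, both contractions are small. So the diagram is a flop or an isomorphism, and we discard the isomorphisms.

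Let $U=M\setminus I(\varphi)$. The divisor $\sum D_i$ has class $p_0^*\alpha_1-p_r^*\alpha_1$. Over $U$ it is exceptional and numerically $p_0$-trivial, hence zero. Thus every $D_i$ misses $p_0^{-1}(U)$.

By induction, $U$ embeds in each $M_i$, misses the exceptional loci, and satisfies $p_i^{-1}(U)=p_0^{-1}(U)$. Lemma 3.2 gives $\operatorname{codim}(M_i\setminus U)=k$. So every flop has codimension at least $k$. This proves (1), and $k\le n$ follows from (3.3).

If $k=n$, then each $\operatorname{Sing}N_i$ is finite by (3.3), and Proposition 3.3 gives (3).

### Proof of (2)

We adapt the symplectic rank argument of [ASV, §5]. Call a closed analytic subset $B$ of a model *thin* if $u^*\sigma^{n-k}=0$ for every holomorphic map $u$ from a manifold into $B$. Closed analytic subsets and finite unions of thin sets are thin. We need three further facts.

**(i)** *Thin sets have codimension $>k$.* Indeed, $\sigma$ has rank at least $2n-2k$ on every subspace of codimension $\le k$.

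**(ii)** *Total transforms of thin sets are thin.* The symplectic forms agree on a common resolution, and the vanishing of a form can be checked after a surjective base change.

**(iii)** *For a flop of codimension $\ge k$, a closed analytic set $B\subset\pi^{-1}(\Sigma)$ is thin if and only if $\dim\pi(B)<2n-2k$.* This follows from (3.2), because the strata in $\Sigma$ are symplectic of dimension $\le2n-2k$.

By (ii) and (iii), a composition of flops of codimension $>k$ has thin indeterminacy locus, and so does its inverse. By (i), at least one flop in (1) therefore has codimension exactly $k$.

Split the sequence into consecutive blocks, each containing exactly one flop of codimension $k$. Write a block as $b\circ f\circ a$, where $f=(\pi^+)^{-1}\circ\pi$ is that flop, with base $N$. The sets $I(a^{-1})$ and $I(b)$ are thin. Let $Q\subset N$ be the union of
$$\pi\bigl(I(a^{-1})\bigr),\qquad \pi^+\bigl(I(b)\bigr),\qquad\text{and all strata of dimension }<2n-2k.$$
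This is a closed analytic set, and $\dim(Q\cap\Sigma)<2n-2k$ by (iii). By Proposition 3.3, $f$ is a Mukai elementary transformation in codimension $k$ over $N\setminus Q$.

The set $\pi^{-1}(Q)$ lies in the union of $I(a^{-1})$, the total transform of $I(b)$, and $\pi^{-1}(Q\cap\Sigma)$. So it is thin. Likewise $(\pi^+)^{-1}(Q)$ is thin.

Remove the total transforms of these two sets from the source of $a$ and the target of $b$, respectively. By (i) and (ii), the removed sets have codimension $>k$. On what remains, $a$ and $b$ are isomorphisms with the two preimages of $N\setminus Q$. Hence $b\circ f\circ a$ is a Hu–Yau transformation of codimension $k$. ∎

## References

- [ASV] E. Amerik, A. Soldatenkov, M. Verbitsky, *Birational geometry of hyperkähler manifolds and the Hu–Yau conjecture*, arXiv:2510.24454.
- [AV] E. Amerik, M. Verbitsky, *Rational curves on hyperkähler manifolds*, IMRN (2015).
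- [Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).
- [BL] B. Bakker, C. Lehn, *The global moduli theory of symplectic varieties*, J. reine angew. Math. 790 (2022).
- [Be] A. Beauville, *Variétés kählériennes dont la première classe de Chern est nulle*, J. Differential Geom. 18 (1983); *Some remarks on Kähler manifolds with $c_1=0$*, Progr. Math. 39 (1983).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [Bo] S. Boucksom, *Divisorial Zariski decompositions on compact complex manifolds*, Ann. Sci. ÉNS 37 (2004).
- [BHL] D. Burns, Y. Hu, T. Luo, *HyperKähler manifolds and birational transformations in dimension 4*, arXiv:math/0004154.
- [CMSB] K. Cho, Y. Miyaoka, N. Shepherd-Barron, *Characterizations of projective space and applications to complex symplectic manifolds*, Adv. Stud. Pure Math. 35 (2002).
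- [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ÉNS 6 (1973).
- [Fu] O. Fujino, *Minimal model program for projective morphisms between complex analytic spaces*, arXiv:2201.11315.
- [HX] C. Hacon, L. Xie, *On the Kähler MMP and the transcendental base-point-free theorem*, arXiv:2607.24986.
- [HN] A. Höring, C. Novelli, *Mori contractions of maximal length*, Publ. RIMS 49 (2013).
- [HY] Y. Hu, S.-T. Yau, *HyperKähler manifolds and birational transformations*, Adv. Theor. Math. Phys. 6 (2002).
- [Hu] D. Huybrechts, *The Kähler cone of a compact hyperkähler manifold*, Math. Ann. 326 (2003).
- [Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. reine angew. Math. 600 (2006).
- [K96] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.
- [K13] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.
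- [KM92] J. Kollár, S. Mori, *Classification of three-dimensional flips*, J. Amer. Math. Soc. 5 (1992).
- [KM98] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [LL] D. Li, Y. Li, *Isolated symplectic singularities admitting symplectic resolutions*, arXiv:2611.04630.
- [Ma] E. Markman, *Brill–Noether duality for moduli spaces of sheaves on K3 surfaces*, J. Algebraic Geom. 10 (2001).
- [Na] N. Nakayama, *The lower semi-continuity of the plurigenera of complex varieties*, Adv. Stud. Pure Math. 10 (1987).
- [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.
- [WW] J. Wierzba, J. Wiśniewski, *Small contractions of symplectic 4-folds*, Duke Math. J. 120 (2003); section numbers refer to arXiv:math/0201028.
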